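# Continuity of the phase transition for Gaussian level-set percolation with summable correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is no infinite cluster at the critical level for a broad class of positively correlated Gaussian fields on $\mathbb Z^d$, $d\ge2$, with summable covariance. The class contains the massive Gaussian free field for every mass, the lattice Bargmann–Fock field, and fields with covariance of order $|x|^{-\alpha}$ for every $\alpha>d$. The result also covers the massless free field restricted to slabs of codimension at least three. The main tool is a selection inequality on finite graphs. For independent percolation it proves a conjecture of Flammant. We transfer it to Gaussian fields by hypercontractivity.

## 1. Introduction

Let $\varphi$ be a Gaussian field on $\mathbb Z^d$, and let $h_*$ be the critical level for percolation of $\{\varphi\ge h\}$. Much is known for $h\ne h_*$. The transition is sharp for the free field [DGRS] and for many other fields [Sev, Mui]. Goswami, Rodriguez and Severo [GRS] determined the decay of the radius of finite free-field clusters at every $h\ne h_*$. These results do not decide whether the cluster of the origin is finite at $h_*$.

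**Previous results.** For Bernoulli percolation, Kozma and Nitzan [KN] reduced $\theta(p_c)=0$ to a gluing inequality on finite graphs. That inequality was proved in 2026 [Led, BL, OAI]; see [Gou, Jor] for expositions. Critical non-percolation is now also known for Bernoulli bond percolation on quasi-transitive graphs [OAI] and for fast-decaying independent long-range models [Pei]. The gluing inequality itself extends to the random-cluster model [JLS].

These proofs use the fact that revealing a larger cluster can only hurt connections outside it. A Gaussian field has no such monotonicity, because a revealed open site raises the field elsewhere. For correlated lattice fields, critical non-percolation was known in the plane under decay assumptions (see [Bal]). It was also known for the exactly solvable free field on the metric graph [Lup]. To my knowledge, for $d\ge3$ it was not known for any of the correlated examples below.

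### Main theorem

Let $d\ge2$, let $\mathsf H$ be a finite connected graph, and let $\mathbb G=\mathbb Z^d\times\mathsf H$. The main case is $\mathsf H=\{\text{point}\}$. Write $\bar x$ for the $\mathbb Z^d$-coordinate of $x\in\mathbb G$, and $|\cdot|$ for the sup norm. Let $\varphi$ be a centred Gaussian field on $\mathbb G$ whose covariance $K$ satisfies the following.

- **(A1)** $K(x,y)\ge0$, and $K$ is invariant under the translations, coordinate permutations and coordinate reflections of $\mathbb Z^d$.
- **(A2)** $K(x,y)\le \bar K(\bar x-\bar y)$, where $\sum_z\bar K(z)<\infty$ and $\bar K(z)=O(|z|^{-d})$.
- **(A3)** $K\succeq\lambda I$ for some $\lambda>0$.

Here $\succeq$ is the order on quadratic forms. On $\mathbb Z^d$, (A3) says that the spectral density is strictly positive.

Let $\theta(h)$ be the probability that $\{0\}\times\mathsf H$ meets an infinite cluster of $\{\varphi\ge h\}$, and let $h_*=\sup\{h:\theta(h)>0\}$.

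**Theorem 1.** *Assume (A1)–(A3). Then $h_*$ is finite, $\{\varphi\ge h_*\}$ almost surely has no infinite cluster, and $\theta$ is continuous on $\mathbb R$.*

The theorem applies to the following fields.

1. The **massive free field** on $\mathbb Z^d$, with $K=(\mu^2-\Delta)^{-1}$, for every $d\ge2$ and every mass $\mu>0$.
2. The **massless free field** on $\mathbb Z^D$, restricted to $\mathbb Z^d\times\{0,\dots,L\}^{D-d}$, for $2\le d\le D-3$ and $L\ge0$. Here $h_*$ is the critical level of the slab. The assumptions hold because the Green function is $O(|x-y|^{2-D})$ and dominates $\frac12I$.
3. The **lattice Bargmann–Fock field**, with covariance $e^{-c\|x-y\|_2^2}$, and the fields with covariance $(1+\|x-y\|_2^2)^{-\alpha/2}$ for $\alpha>d$. For the first, (A3) follows from Poisson summation. The second covariance is a mixture of covariances of the first type.
4. Any field satisfying (A1) and (A2), after adding an arbitrarily small independent white noise.

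**What is not proved.** The massless free field on the full lattice, which is the model of [GRS], has non-summable covariance and is not covered. I was not able to settle that case. The obstruction is the dependence on $\Lambda/\lambda$ in Theorem 3 below.

### The selection inequalities

Consider a finite directed graph with vertex set $\mathsf V$, where an undirected edge counts as two arcs. A configuration $\omega\in\{0,1\}^{\mathsf V}$ declares each vertex open or closed. A path is open if all its vertices are open.

Fix $O,A\subset\mathsf V$. Let $\mathcal C$ be the set of endpoints of open paths starting in $O$, and write $O\to A$ if $\mathcal C\cap A\neq\emptyset$. Given events $(E_a)_{a\in A}$, put
$$\mathrm{Fail}=\{O\to A\}\cap\{E_a\text{ fails for every }a\in\mathcal C\cap A\}.$$

**Theorem 2.** *There is a universal constant $C_0$ with the following property. Let $\omega$ have independent coordinates, and let $\delta\in(0,1)$. Suppose that, for every $a\in A$, we have $\mathbb P(E_a)\ge1-\delta$ and $\mathbb P(E_a\mid\omega)$ is an increasing function of $\omega$. Then*
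$$\mathbb P(\mathrm{Fail})\le\frac{C_0}{\log(1/\delta)}\,\mathbb P(O\to A).$$

Bond percolation is included: subdivide the edges and make the original vertices surely open. Theorem 2 therefore proves the main conjecture of Flammant [Fla]. He proved it for planar graphs with $O$ a single vertex and $O\cup A$ on the outer face. He also showed that it is false if the events $\{a\in\mathcal C\}$ are replaced by general increasing events. The Kozma–Nitzan inequality concerns the special case $E_a=\{a\leftrightarrow t\}$.

**Theorem 3.** *Let $\psi$ be a Gaussian vector on $\mathsf V$ with covariance $\lambda I\preceq K\preceq\Lambda I$, where $\lambda>0$. Declare $x$ open if $\psi_x\ge h_x$, where $h_x\in[-\infty,\infty]$. Let $J\subset\mathsf V$ satisfy $K(x,y)\ge0$ for all $x\in J$ and $y\in\mathsf V$. Let $\delta\in(0,1)$, and let each $E_a$ be an increasing event of $\psi_J$ with $\mathbb P(E_a)\ge1-\delta$. Then*
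$$\mathbb P(\mathrm{Fail})\le\frac{C}{\log(1/\delta)}\,\mathbb P(O\to A),$$
*where $C$ depends only on $\Lambda/\lambda$.*

Allowing arbitrary increasing events is what makes the dependent case accessible. Given everything except a white-noise component, a Gaussian excursion set is an independent percolation. However, the cluster might visit only points where the conditioned part of the field is unfavourable. Being favourable is again an increasing event, so Theorem 2 can be applied repeatedly. Hypercontractivity makes the resulting errors summable.

The proofs do not use the Kozma–Nitzan inequality. In particular, taking $K=I$ gives a new proof of $\theta(p_c)=0$ for Bernoulli site percolation on $\mathbb Z^d$.

**Tools and credit.** Besides Harris's inequality and Itô's formula, we use the following results.

- Increasing functions of a Gaussian vector with nonnegative covariances are positively correlated [Pit].
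- Let $(\xi,Z)$ be centred and jointly Gaussian, with $\operatorname{Cov}\xi=\operatorname{Cov}Z=\Gamma$ and $\operatorname{Cov}(Z,\xi)=\rho\Gamma$, where $0<\rho<1$. Then $\|\mathbb E[g(Z)\mid\xi]\|_q\le\|g(Z)\|_2$ for $q=1+\rho^{-2}$ [Nel].
- Translation-invariant percolation on $\mathbb G$ with finite energy has at most one infinite cluster [BK]. This is used only for the continuity of $\theta$ below $h_*$.

Lemma 4 and its proof follow van den Berg, Häggström and Kahn [BHK]. The continuous revealing in Section 2 is a form of stochastic localization [Eld], and inequality (2) is analogous to the partial FKG inequality of [Fla]. White-noise decompositions of the free field are used in [GRS]. The seeds and steering in Section 4 come from [GM, KN].

## 2. Proof of Theorem 2

We assign to each $a\in A$ a nonnegative martingale that moves upwards when an explored vertex becomes more likely to be open. Such a martingale is negatively correlated with $E_a^c$. We then show that a bounded total initial value suffices to leave substantial mass on $\mathcal C\cap A$, on most of the event $\{O\to A\}$.

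### 2.1 Three lemmas

For $p\in[0,1]^{\mathsf V}$, let $\mathbb P_p$ be the product measure, and put $u(X,S)=\mathbb P_p(X\not\to S)$.

**Lemma 4.** *If $X\subset X'$ and $S\subset S'$, then $u(X',S')\,u(X,S)\le u(X',S)\,u(X,S')$.*

*Proof.* By continuity, assume $0<p_x<1$ for all $x$. Let $\mathcal K(\omega)$ be the set of endpoints of open paths starting in $X$. Let $\mathcal D(\omega)$ be the set of starting points of open paths ending in $S$. For $U\subset\mathsf V$, put
$$U^+=X\cup U\cup\{\text{out-neighbours of }U\},\qquad U^-=S\cup U\cup\{\text{in-neighbours of }U\}.$$
Write $\omega\setminus U$ for $\omega$ with the vertices of $U$ closed.

Suppose $U\cap S=\emptyset$. The event $\{\mathcal K=U\}$ depends only on the vertices of $U^+$. On this event, no open path ending in $S$ meets $U^+$. So, given $\mathcal K=U$, the set $\mathcal D$ has the law of $\mathcal D(\omega'\setminus U^+)$, where $\omega'$ is a fresh sample. The symmetric statement holds given $\mathcal D$.

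Take independent samples $\omega_j,\omega_j'$ and define
$$\mathcal K_0=\emptyset,\qquad \mathcal D_j=\mathcal D(\omega_j'\setminus\mathcal K_{j-1}^+),\qquad\mathcal K_j=\mathcal K(\omega_j\setminus\mathcal D_j^-).$$
The law $\nu$ of $\mathcal K$ given $X\not\to S$ is stationary for the chain $(\mathcal K_j)$. From any state the chain jumps to $\emptyset$ with probability at least $\prod_x(1-p_x)$, so it converges to $\nu$. Each $\mathcal K_j$ is increasing in the $\omega_i$ and decreasing in the $\omega_i'$. By Harris's inequality, increasing functions are therefore positively correlated under $\nu$.

The function $g(U)=\mathbb P(X'\cap\mathcal D(\omega'\setminus U^+)=\emptyset)$ is increasing, and $g'(U)=1\{U\cap S'=\emptyset\}$ is decreasing. Hence
$$\frac{u(X',S')}{u(X,S)}\le\nu[gg']\le\nu[g]\,\nu[g']=\frac{u(X',S)}{u(X,S)}\cdot\frac{u(X,S')}{u(X,S)}.\qquad\square$$

Write $A=\{a_1,\dots,a_n\}$ and fix $z\in(0,1)$. For $0\le i\le n$, define
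$$u_i(p)=\mathbb E_p\big[z^{|\mathcal C\cap\{a_1,\dots,a_i\}|}\big].$$
Then $1=u_0\ge u_1\ge\dots\ge u_n\ge z^n$. Call $x$ *accessible* for $p$ if there is a path from $O$ to $x$ on which every vertex $y\ne x$ has $p_y=1$.

**Lemma 5.** *If $x$ is accessible, then the numbers $b_i=-u_i^{-1}\,\partial u_i/\partial p_x$ satisfy $0=b_0\le b_1\le\dots\le b_n$.*

*Proof.* Add vertices $a_i^*$, open with probability $1-z$, and arcs $a_i\to a_i^*$. With $S_i=\{a_1^*,\dots,a_i^*\}$, we have $u_i=\mathbb P(O\not\to S_i)$.

Let $u_i^0$ and $u_i^1$ be the values of $u_i$ at $p_x=0$ and $p_x=1$. Let $O'$ consist of $O$ and the out-neighbours of $x$ in the enlarged graph. Computing $u(\cdot,\cdot)$ with $p_x=0$, we have $u_i^0=u(O,S_i)$. Since $x$ is accessible, we also have $u_i^1=u(O',S_i)$.

By Lemma 4, $y_i=1-u_i^1/u_i^0$ is nondecreasing in $i$. So is $b_i=y_i/(1-p_xy_i)$. $\square$

**Lemma 6.** *If $g:[0,\infty)\to[0,1]$ is integrable and $0<\eta<1$, then*
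$$\int_0^\infty g(s)^{1+\eta}\,s\,ds\ge\frac{1-\eta^2}{2}\Big(\int_0^\infty g(s)\,ds\Big)^2.$$

*Proof.* Let $m(t)$ be the Lebesgue measure of $\{g>t\}$. Since $\int_{\{g>t\}}s\,ds\ge m(t)^2/2$, the left side is at least $\frac{1+\eta}2\int_0^1t^\eta m(t)^2\,dt$. By Cauchy–Schwarz,
$$\Big(\int g\Big)^2=\Big(\int_0^1m(t)\,dt\Big)^2\le\frac1{1-\eta}\int_0^1t^\eta m(t)^2\,dt.\qquad\square$$

### 2.2 The exploration

Let $p(0)$ be the parameter vector of $\omega$, and let $\mathsf B$ be a Brownian motion. Pick the first accessible vertex $x$, in a fixed order, with $0<p_x<1$. Run $dp_x=d\mathsf B$ until $p_x$ hits $0$ or $1$, keeping the other coordinates fixed. Repeat until no such vertex remains. This happens at an almost surely finite time $T$. Finally, sample $\omega$ from $\mathbb P_{p(T)}$.

For every function $\Phi$, the map $p\mapsto\mathbb E_p\Phi$ is affine in each coordinate. So $\mathbb E_{p(t)}\Phi$ is a bounded martingale, and $\omega$ has the original law. Given $\omega$ and $\mathsf B$, sample the indicators of the $E_a$ from their original conditional law given $\omega$.

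At time $T$ the cluster $\mathcal C$ is determined: it consists of the accessible vertices with $p_x(T)=1$. In particular,
$$u_i(p(T))=u_{i-1}(p(T))\quad\text{if }a_i\notin\mathcal C.\tag{1}$$

### 2.3 The martingales

Fix $\kappa,\alpha>0$ and $\eta\in(0,1)$. Evaluate $u_i$ at $p(t)$, and let $b_i$ refer to the vertex being explored. All the processes below are bounded, so optional stopping at $T$ is legitimate.

Put $W_i=\kappa+\log(u_{i-1}/u_i)\ge\kappa$. Since $du_i=-b_iu_i\,d\mathsf B$, Itô's formula gives
$$dW_i=(b_i-b_{i-1})\,d\mathsf B+\tfrac12(b_i^2-b_{i-1}^2)\,dt.$$
Define
$$\alpha_i(t)=\alpha\exp\Big(-\int_0^t\frac{b_i^2-b_{i-1}^2}{2W_i}\,ds\Big)\le\alpha,\qquad X_i=\alpha_iW_i.$$
Then $dX_i=\alpha_i(b_i-b_{i-1})\,d\mathsf B$, and the coefficient is nonnegative by Lemma 5.

Let $\Phi_i(\omega)=\mathbb P(E_{a_i}^c\mid\omega)$ and $M_i(t)=\mathbb E_{p(t)}\Phi_i$. Since $\Phi_i$ is decreasing, the coefficient of $d\mathsf B$ in $dM_i$ is nonpositive. Thus $X_iM_i$ is a supermartingale, and
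$$\mathbb E\big[X_i(T)\,1_{E_{a_i}^c}\big]\le\delta\,\alpha\,W_i(0).\tag{2}$$

It remains to show that the discount factors $\alpha_i$ do not destroy the mass. Put
$$\gamma=1-\eta^2,\qquad f(v)=(1+v^{-\eta})^{-1/\eta}\quad(v>0).$$
Then $0<f(v)\le\min(1,v)$ and $f(v)-vf'(v)=f(v)^{1+\eta}$.

Let $Y=\gamma\sum_if(\alpha_i)W_i$. At a given time, let $g$ equal $f(\alpha_i)$ on $[b_{i-1},b_i)$, and let $g=0$ on $[b_n,\infty)$. These intervals are disjoint by Lemma 5. Then
$$dY=\gamma\Big(\int g\Big)d\mathsf B+\gamma\Big(\int g(s)^{1+\eta}s\,ds\Big)dt.$$
By Lemma 6, the drift is at least half the square of the diffusion coefficient. So $e^{-Y}$ is a supermartingale.

Write $u=u_n(p(0))$. Since $\sum_iW_i(0)=n\kappa+\log(1/u)$, we get
$$\mathbb E\big[1-e^{-Y(T)}\big]\ge1-u^{\gamma f(\alpha)}\ge\gamma f(\alpha)(1-u).\tag{3}$$

### 2.4 Conclusion

Let $\mathcal G$ be the event that $E_a$ holds for some $a\in\mathcal C\cap A$. By (1), $X_i(T)\le\alpha\kappa$ whenever $a_i\notin\mathcal C$. Since $Y\le\sum_iX_i$,
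$$1-e^{-Y(T)}\le1_{\mathcal G}+n\alpha\kappa+\sum_iX_i(T)\,1_{E_{a_i}^c}.$$
Take expectations, use (2) and (3), and let $\kappa\to0$. This gives
$$\mathbb P(\mathcal G)\ge\gamma f(\alpha)(1-u)-\delta\alpha\log(1/u).$$

Let $\pi=\mathbb P(O\to A)$, which we may assume is positive. Choose $z\in(0,1)$ so that $1-u=\gamma\pi$. Then $u\ge\eta^2$, and $\log(1/u)\le(1-u)/u\le\pi\eta^{-2}$. Choose $\alpha=\eta^{-3/\eta}$, so that $f(\alpha)=(1+\eta^3)^{-1/\eta}\ge\gamma$. We obtain
$$\mathbb P(\mathrm{Fail})=\pi-\mathbb P(\mathcal G)\le\pi\big(3\eta^2+\delta\,\eta^{-2-3/\eta}\big).$$

Put $L=\log(1/\delta)$. If $L>1$, take $\eta=L^{-1/2}$. The bracket becomes
$$3/L+L\exp\big(-L+\tfrac32\sqrt L\log L\big)\le C_0/L.$$
If $L\le1$, the theorem is trivial provided $C_0\ge1$. $\square$

## 3. Proof of Theorem 3

By shifting and scaling, assume that $\psi$ is centred and $\lambda=2$. Write
$$\psi=\xi+\zeta,$$
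where $\zeta$ has i.i.d. standard Gaussian coordinates and $\xi$ is an independent centred Gaussian vector with covariance $\Gamma=K-I$. Then $I\preceq\Gamma\preceq\Lambda I$, and the rows of $\Gamma$ indexed by $J$ are nonnegative.

Let $\pi=\mathbb P(O\to A)$. For a family $\mathbf U=(U_a)_{a\in A}$ of increasing Borel subsets of $\mathbb R^J$ and a random vector $Z$, put
$$\mathcal F(Z,\mathbf U)=\mathbb P\big(O\to A,\ Z_J\notin U_a\text{ for all }a\in\mathcal C\cap A\big).$$
The cluster $\mathcal C$ is always the one defined by $\psi$.

**One conditioning step.** Suppose $Z=\rho\xi+B\zeta+\chi$. Here $\rho\ge0$ is a number, $B$ is a matrix whose rows indexed by $J$ are nonnegative, and $\chi$ is independent of $(\xi,\zeta)$. For $\delta'\in(0,1)$, the sets
$$U_a'=\big\{v\in\mathbb R^J:\ \mathbb P\big(\rho v+(B\zeta+\chi)_J\notin U_a\big)\le\delta'\big\}$$
are increasing. We claim that
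$$\mathcal F(Z,\mathbf U)\le\mathcal F(\xi,\mathbf U')+\frac{C_0\,\pi}{\log(1/\delta')}.\tag{4}$$

To see this, condition on $\xi$. The states $\omega_x=1\{\zeta_x\ge h_x-\xi_x\}$ are then independent. Given also $\omega$, the $\zeta_x$ are independent and stochastically increasing in $\omega_x$. Hence $\mathbb P(Z_J\in U_a\mid\xi,\omega)$ is increasing in $\omega$.

Apply Theorem 2 with target set $A'=\{a:\xi_J\in U_a'\}$ and events $\{Z_J\in U_a\}$. After averaging over $\xi$, the part of $\mathcal F(Z,\mathbf U)$ on which $O\to A'$ is at most the last term of (4). The part on which $O\not\to A'$ is at most $\mathcal F(\xi,\mathbf U')$. This proves (4).

First use (4) with $Z=\psi$, with the sets defining the $E_a$, and with $\delta'=\sqrt\delta$. By Markov's inequality, the resulting family $\mathbf U^0$ satisfies $\mathbb P(\xi_J\notin U_a^0)\le\delta_0:=\sqrt\delta$ for all $a$. Moreover,
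$$\mathbb P(\mathrm{Fail})\le\mathcal F(\xi,\mathbf U^0)+\frac{2C_0\,\pi}{\log(1/\delta)}.\tag{5}$$

**A self-reproducing coupling.** Now put $\beta=1/\Lambda$, $\rho=1-\beta$ and
$$Z=\rho\xi+\beta\Gamma\zeta+\chi,$$
where $\chi$ is an independent centred Gaussian vector with covariance $(1-\rho^2)\Gamma-\beta^2\Gamma^2$. This matrix is positive semidefinite because $\beta^2\Gamma\preceq\beta I\preceq(1-\rho^2)I$. Direct computation gives
$$\operatorname{Cov}Z=\Gamma,\qquad\operatorname{Cov}(Z,\psi)=\Gamma=\operatorname{Cov}(\xi,\psi),\qquad\operatorname{Cov}(Z,\xi)=\rho\Gamma.$$

The first two identities say that $(\psi,Z)$ and $(\psi,\xi)$ have the same law. Therefore $\mathcal F(\xi,\mathbf U)=\mathcal F(Z,\mathbf U)$ for every $\mathbf U$, and (4) can be iterated. The third identity allows us to use hypercontractivity.

**Iteration.** Put
$$q=1+\rho^{-2}>2,\qquad c=\frac{q-2}{4q},\qquad r=\frac{q+2}4>1,\qquad\delta_k=\delta_0^{\,r^k}.$$
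Suppose that $\mathbb P(\xi_J\notin U_a^k)\le\delta_k$ for all $a$. Let $\mathbf U^{k+1}=(\mathbf U^k)'$, defined with $\delta'=\delta_k^{\,c}$. By Markov's inequality and hypercontractivity,
$$\mathbb P(\xi_J\notin U_a^{k+1})\le\delta_k^{-cq}\,\big\|\mathbb P(Z_J\notin U_a^k\mid\xi)\big\|_q^q\le\delta_k^{\,q/2-cq}=\delta_{k+1}.$$
By (4),
$$\mathcal F(\xi,\mathbf U^k)\le\mathcal F(\xi,\mathbf U^{k+1})+\frac{C_0\,\pi}{c\,r^k\log(1/\delta_0)}.$$
Finally, $\mathcal F(\xi,\mathbf U^k)\le|A|\,\delta_k\to0$. Summing over $k$ and using (5) proves the theorem. $\square$

## 4. Proof of Theorem 1

We identify each set $S\subset\mathbb Z^d$ with $S\times\mathsf H$, and measure distances in the $\mathbb Z^d$-coordinate. By (A2) and (A3), after scaling $\varphi$ we may assume
$$4I\preceq K\preceq\Lambda I.$$

Let $B_r=[-r,r]^d\cap\mathbb Z^d$. An *orthant face* of $B_\ell$ is a set of the form
$$F=\{x\in B_\ell:\ s_ix_i=\ell,\ \ s_jx_j\ge0\text{ for }j\ne i\},$$
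where $1\le i\le d$ and $s\in\{\pm1\}^d$. There are $d2^d$ of them, and they cover the boundary of $B_\ell$. Consider the condition
$$\mathbb P\big(B_m\not\leftrightarrow F\text{ in }B_\ell\cap\{\varphi\ge h\}\big)<\delta.\tag{6}$$
By symmetry, it does not depend on $F$. We prove that it is a finite-size criterion for percolation.

**Proposition 7.** *There is $\delta>0$ such that for every $m\ge1$ and $h_0\in\mathbb R$ there is $\ell_0\ge m$ with the following property. If (6) holds for some $\ell\ge\ell_0$ and $h\le h_0$, then $\theta(h)>0$.*

### 4.1 Extending a connection by one step

We need an estimate that survives conditioning. For a finite set $J\subset\mathbb G$, a *$J$-model at level $h$* consists of a finite set $\mathsf V$ with $J\subset\mathsf V\subset\mathbb G$, a Gaussian vector $\psi$ on $\mathsf V$, and thresholds $h_x\in[-\infty,\infty]$. They must satisfy:

- the covariance $K'$ of $\psi$ obeys $2I\preceq K'\preceq2\Lambda I$;
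- $K'(x,y)\ge0$ for all $x\in J$ and $y\in\mathsf V$;
- $\psi_J$ has the law of $\varphi_J$, and $h_x=h$ on $J$.

A vertex is open if $\psi_x\ge h_x$, and connections are taken within $\mathsf V$.

Given $R$ and $\ell$, call a pair of boxes $(Q,Q')$ a *step* if for every $v\in Q+B_R$ there is an orthant face $F$ of $B_\ell$ with $v+F\subset Q'$.

**Lemma 8.** *For every $\varepsilon>0$ there is $\delta\in(0,\varepsilon)$ such that, for every $m\ge1$ and $h_0\in\mathbb R$, there is $R>m$ with the following property. Suppose that $\ell\ge m$, that $h\le h_0$, and that (6) holds. Let $(Q,Q')$ be a step with $Q+B_{R+\ell}\subset J$. Then in every $J$-model at level $h$, and for every $O\subset\mathsf V$ disjoint from $Q+B_R$,*
$$\mathbb P(O\leftrightarrow Q,\ O\not\leftrightarrow Q')\le\varepsilon.$$

*Proof.* Let $\delta<1/16$ and $R=k(2m+1)$, with $\delta$ and $k$ to be chosen. Partition $\mathbb Z^d$ into blocks $b=v_b+B_m$. We consider only the blocks contained in $Q+B_R$, and write $D$ for their union. Let $b^+$ consist of $b$ and its neighbouring vertices.

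Decompose $\psi=\psi'+\zeta$. Here $\zeta$ is i.i.d. standard Gaussian on $D$ and zero elsewhere, and $\psi'$ is an independent Gaussian vector. The covariance of $\psi'$ lies between $I$ and $2\Lambda I$, and its rows indexed by $J$ are nonnegative.

On $J$, the coordinates of $\psi'$ are centred and have variance at most $\Lambda$. So we can choose $M=M(m,h_0,\delta)$ such that, for every block $b$,
$$\mathbb P(\psi'\ge h_0-M\text{ on }b)\ge1-\delta.$$

Call $b$ a *seed* if $\zeta\ge M$ on $b$. This has probability $s=s(m,h_0,\delta)>0$. Call $b$ *touched* if the cluster $\mathcal C$ of $O$ meets $b^+$.

Let $T_b$ be the event that $b\leftrightarrow Q'$ within $v_b+B_\ell$. By (6) and the definition of a step, $\mathbb P(T_b^c)<\delta$. Call $b$ *good* if $\mathbb P(T_b^c\mid\zeta)\le\sqrt\delta$. Being good is an increasing event of $\zeta$, and has probability at least $1-\sqrt\delta$.

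*(i) Some seed is touched.* Condition on $\psi'$, which fixes the states outside $D$. Repeatedly pick an unrevealed block adjacent to the cluster of $O$ formed by the vertices already known to be open, and reveal $\zeta$ on that block. Every revealed block is touched. Given the past, it is a seed with probability $s$.

Since $O\cap D=\emptyset$, every block meeting $\mathcal C$ is eventually revealed. A path from $O$ to $Q$ contains points at distances $0,\,2m+1,\dots,(k-1)(2m+1)$ from $Q$. These points lie in $k$ distinct blocks of $D$. Hence
$$\mathbb P(O\leftrightarrow Q,\text{ no seed is touched})\le(1-s)^k.\tag{7}$$

*(ii) Some good seed is touched.* Enlarge the graph by adding a copy $x^*$ of each $x\in D$, with field value $\zeta_x$ and threshold $M$. Arrange the copies of the vertices of each block $b$ in a directed path. Add an arc from each vertex of $b^+$ to the first vertex of this path, and let $a_b$ be its last vertex. Connections in the original graph are unchanged, and $O\to a_b$ exactly when $b$ is a touched seed.

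The covariance form of the enlarged Gaussian vector is
$$(f,g)\mapsto\langle f,\operatorname{Cov}(\psi')f\rangle+\|f_D+g\|_2^2.$$
It lies between $\frac13I$ and $(2\Lambda+2)I$, and its rows indexed by the copies are nonnegative. Apply Theorem 3 with $E_{a_b}=\{b\text{ is good}\}$, which depends only on the copies. We get
$$\mathbb P(\text{some seed is touched, but no good seed is})\le\frac{C(\Lambda)}{\log(1/\delta)}.\tag{8}$$

*(iii) The cluster reaches $Q'$.* Return to the original graph and condition on $\zeta$. Let $A$ be the union of the sets $b^+$ over all good seeds $b$. For $a\in A$, choose a good seed $b$ with $a\in b^+$, and put
$$E_a=T_b\cap\{\psi'\ge h_0-M\text{ on }b\}.$$
This is an increasing event of $\psi'_J$. Its conditional probability is at least $1-2\sqrt\delta\ge1-\delta^{1/4}$.

On $E_a$ the whole block $b$ is open. So if $a\in\mathcal C$ and $E_a$ holds, then $O\leftrightarrow Q'$. Apply Theorem 3 to $\psi'$ with thresholds $h_x-\zeta_x$, and average over $\zeta$. We get
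$$\mathbb P(\text{some good seed is touched},\ O\not\leftrightarrow Q')\le\frac{C(\Lambda)}{\log(1/\delta)}.\tag{9}$$

Choose $\delta<\varepsilon$, depending only on $\varepsilon$ and $\Lambda$, so that (8) and (9) are each at most $\varepsilon/3$. Then choose $k$ so that (7) is at most $\varepsilon/3$. $\square$

### 4.2 From one cell to the next

Fix a small $\varepsilon>0$, depending only on $d$, to be specified in Section 4.3. Put $\varepsilon'=(d+8)\varepsilon$, and take $\delta$ and $R$ from Lemma 8. Assume that $\ell\ge(2d+8)R$, that $h\le h_0$, and that (6) holds.

Let $Q=c+\prod_i[-t_i,t_i]$, with all $t_i\ge\ell$. Each of the following operations produces a box $Q'$ such that $(Q,Q')$ is a step.

- *Translation.* Replace $c$ by $c+\ell e$, where $e$ is a signed coordinate vector, and replace every $t_i$ by $t_i+R$.
- *Folding in direction $i$*, allowed when $t_i+R\le2\ell$. Replace $t_i$ by $\ell$, and replace every other $t_j$ by $t_j+R$.

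Indeed, given $v\in Q+B_R$, choose the face in direction $e$ for a translation. For a fold, choose the face in direction $i$ that points towards $c$. In every other coordinate, choose the sign that points towards $c$.

For $w\in\mathbb Z^2\subset\mathbb Z^d$, define the *cell* and its *core* by
$$D_w=8\ell w+[-4\ell,4\ell)^d,\qquad Q_w=8\ell w+B_{\ell+dR}.$$
For neighbours $w,w'$, put
$$N(w,w')=D_w\cup D_{w'},\qquad J(w,w')=[8\ell w,8\ell w']+B_{3\ell},$$
where the brackets denote a segment. The set $J(w,w')$ is at distance at least $\ell$ from the complement of $N(w,w')$.

Start from $Q_w$, make eight translations towards $w'$, and then fold once in each direction. Before each of these steps we have $t_i+R\le\ell+(2d+8)R\le2\ell$ for all $i$. So the folds are allowed, and $Q+B_{R+\ell}\subset J(w,w')$ throughout. The last box is contained in $Q_{w'}$. By Lemma 8 and a union bound,
$$\mathbb P(O\leftrightarrow Q_w,\ O\not\leftrightarrow Q_{w'})\le\varepsilon'\tag{10}$$
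in every $J(w,w')$-model at level $h$, for every $O$ disjoint from $J(w,w')$.

We also need a starting estimate. Let $e$ be a neighbour of $0$ in $\mathbb Z^2$. By (6), $B_m$ is connected to the box $2\ell e+B_\ell$ with probability at least $1-\delta$. From this box, make six translations and $d$ folds. Each set $Q+B_R$ encountered lies in $\{x\cdot e\ge\ell-R\}$, so it avoids $B_m$. Applying Lemma 8 to $\varphi$ itself gives
$$\mathbb P\big(B_m\not\leftrightarrow Q_e\text{ in }N(0,e)\cap\{\varphi\ge h\}\big)\le\delta+(d+6)\varepsilon\le\varepsilon'.\tag{11}$$

### 4.3 Proof of Proposition 7

Take $O=B_m$, and declare the site $0\in\mathbb Z^2$ examined and accepted. At each stage, take the first unexamined site $w'$, in a fixed order, that has an accepted neighbour. Call its first accepted neighbour its *parent*. Accept $w'$ if $O\leftrightarrow Q_{w'}$ in $\{\varphi\ge h\}$ within the union of $D_{w'}$ and the cells accepted so far. Otherwise reject $w'$.

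If this procedure never stops, then infinitely many sites are accepted, and $B_m$ meets an infinite cluster.

**Claim.** *Let $\ell$ be sufficiently large, and let $(w_i,w_i')_{i\le k}$ be disjoint pairs of neighbours in $\mathbb Z^2\setminus\{0\}$. Then*
$$\mathbb P(w_i'\text{ is rejected with parent }w_i\text{ for all }i)\le(4\varepsilon')^{k/2}.\tag{12}$$

*Proof.* It suffices to bound, uniformly in $t$, the probability of the event $\mathcal E$ that this happens within the first $t$ stages. Write $N_i=N(w_i,w_i')$ and $J_i=J(w_i,w_i')$. Work in a finite set $\mathsf V$ containing the $N_i$ and all cells that can be examined by stage $t$.

*Removing distant correlations.* Put $\mathsf E(x,y)=K(x,y)$ if, for some $i$, one of $x,y$ lies in $J_i$ and the other lies outside $N_i$. Otherwise put $\mathsf E(x,y)=0$. Let
$$\tau(\ell)=\sup_x\sum_{y:\,|\bar x-\bar y|\ge\ell}K(x,y).$$
By (A2), $\tau(\ell)\to0$. The Schur test and (A2) give
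$$\|\mathsf E\|_{\rm op}\le\tau(\ell),\qquad\|\mathsf E\|_{\rm HS}^2\le C\sum_i|J_i|\,\ell^{-d}\,\tau(\ell)\le C'k\,\tau(\ell).$$
Take $\ell$ so large that these are at most $1$ and $k$ respectively. This choice does not depend on $k$, on $t$ or on the pairs.

Let $\widetilde{\mathbb P}$ be the centred Gaussian law with covariance $\widetilde K=K-\mathsf E$. Then $3I\preceq\widetilde K\preceq2\Lambda I$. The eigenvalues $\mu_j$ of $\widetilde K^{-1/2}\mathsf E\widetilde K^{-1/2}$ satisfy $|\mu_j|\le1/3$ and $\sum_j\mu_j^2\le k$. Diagonalizing gives
$$\widetilde{\mathbb E}\Big[\big(d\mathbb P/d\widetilde{\mathbb P}\big)^2\Big]=\prod_j(1-\mu_j^2)^{-1/2}\le\exp\Big(\sum_j\mu_j^2\Big)\le4^k.$$
By Cauchy–Schwarz, it remains to show that $\widetilde{\mathbb P}(\mathcal E)\le(\varepsilon')^k$.

Under $\widetilde{\mathbb P}$, the vector $\varphi_{J_i}$ has its original law and is independent of the field outside $N_i$. Conditioning on the field outside $N_i$ therefore changes neither the law of $\varphi_{J_i}$ nor its nonnegative covariances with $\varphi_{N_i}$. The conditional covariance on $N_i$ still lies between $3I$ and $2\Lambda I$, because its inverse is a principal submatrix of $\widetilde K^{-1}$.

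So the conditional law, together with any fixed states outside $N_i$, is a $J_i$-model. Formally, each vertex outside $N_i$ is given an independent $N(0,2)$ variable and the threshold $-\infty$ or $+\infty$.

*Successive failures.* Say that pair $i$ is *activated* at a stage at most $t$ if $w_i$ is chosen for examination at that stage and $w_i'$ is still unexamined. Let $\mathcal R_i$ be the union of the cells accepted before that stage. Say that an activated pair *fails* if
$$O\leftrightarrow Q_{w_i}\quad\text{and}\quad O\not\leftrightarrow Q_{w_i'}\qquad\text{within }\mathcal R_i\cup N_i.$$
On $\mathcal E$, all $k$ pairs are activated and fail.

Let $H_j$ be the event that at least $j$ pairs are activated and the first $j$ of them fail. Let $H_{j,i}$ be the event that $H_j$ holds and pair $i$ is the $(j+1)$-st to be activated.

Both $H_{j,i}$ and the value of $\mathcal R_i$ on it are determined by the field outside $N_i$. Indeed, neither cell of $N_i$ is examined before the activation of pair $i$, and the sets $N_{i'}$ of the earlier pairs are disjoint from $N_i$.

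Condition on the field outside $N_i$, close all vertices outside $\mathcal R_i\cup N_i$, and apply (10). This gives $\widetilde{\mathbb P}(H_{j+1}\cap H_{j,i})\le\varepsilon'\,\widetilde{\mathbb P}(H_{j,i})$. Summing over $i$ yields $\widetilde{\mathbb P}(H_{j+1})\le\varepsilon'\,\widetilde{\mathbb P}(H_j)$. Hence $\widetilde{\mathbb P}(\mathcal E)\le\widetilde{\mathbb P}(H_k)\le(\varepsilon')^k$, which proves the claim. $\square$

By (11), some neighbour of $0$ is rejected with probability at most $4\varepsilon'$. Suppose that none is rejected and that the procedure stops. The accepted set is then finite and connected. So it is surrounded by a $*$-connected circuit of rejected sites, of some length $n\ge4$.

None of these sites has parent $0$, and each parent has at most four children. We can therefore extract $\lceil n/4\rceil$ disjoint parent–child pairs. The circuit and the pairs can be chosen in at most $C_1^n$ ways, where $C_1$ is an absolute constant. By (12),
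$$\mathbb P(\text{the procedure stops})\le4\varepsilon'+\sum_{n\ge4}C_1^n(4\varepsilon')^{n/8}.$$
Choose $\varepsilon$ so that the right side is less than $1$. Then $B_m$ meets an infinite cluster with positive probability, so $\theta(h)>0$ by translation invariance. This proves Proposition 7. $\square$

### 4.4 Completion of the proof

**Finiteness of $h_*$.** The sum of $\varphi$ over $n$ distinct sites has variance at most $\Lambda n$. So for $h>0$, the probability that $\varphi\ge h$ on $n$ given sites is at most $e^{-nh^2/(2\Lambda)}$. The same bound holds for $\varphi\le-h$. Path counting gives $h_*<\infty$, and Peierls' argument in a coordinate plane gives $h_*>-\infty$.

**No infinite cluster at $h_*$.** Suppose that $\theta(h)>0$. The field is mixing because its covariance tends to zero. So an infinite cluster exists almost surely, and $\mathbb P(B_m\not\leftrightarrow\infty)\to0$ as $m\to\infty$.

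For every $\ell\ge m$, positive association and symmetry give
$$\mathbb P(B_m\not\leftrightarrow F\text{ in }B_\ell)^{d2^d}\le\mathbb P(B_m\not\leftrightarrow\partial B_\ell)\le\mathbb P(B_m\not\leftrightarrow\infty).$$
With $\delta$ from Proposition 7, choose $m$ so that (6) holds for all $\ell\ge m$. Take $h_0=h+1$ and $\ell=\ell_0(m,h_0)$.

The probability in (6) involves finitely many nondegenerate Gaussian variables, so it is continuous in $h$. Thus (6) also holds at some level $h'\in(h,h+1)$. By Proposition 7, $\theta(h')>0$.

Every level with $\theta>0$ is therefore strictly below $h_*$. Hence $\theta(h_*)=0$, and by translation invariance there is almost surely no infinite cluster at $h_*$.

**Continuity of $\theta$.** This is the standard argument of van den Berg and Keane [vdBK]. The function $\theta$ is nonincreasing and is an infimum of continuous functions, so it is left-continuous. It vanishes on $[h_*,\infty)$.

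Let $h<h'<h_*$. By (A3) the field has an independent white-noise component, so its excursion sets have finite energy. The infinite cluster at level $h$ is thus unique, and contains the one at level $h'$. If $\{0\}\times\mathsf H$ meets it, then a finite path in $\{\varphi\ge h\}$ joins $\{0\}\times\mathsf H$ to the infinite cluster at level $h'$. Almost surely $\varphi>h$ on this path, so the connection to infinity persists slightly above $h$. Hence $\theta$ is right-continuous at $h$. $\square$
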